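\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Control problem for nonlinear water waves]{Control problem for nonlinear water waves: Runge approximation and global controllability from a patch of the bottom}
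\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the full nonlinear water wave system, in any dimension, when the only control is a volume preserving flux through an arbitrarily small open part of the bottom. With surface tension we prove global approximate controllability in arbitrarily short time, and we show that any prescribed smooth motion of the surface can be followed. Without surface tension we prove approximate controllability in a fixed neighborhood of rest. A size restriction is necessary in that case for solutions obeying the Taylor sign condition. As a preliminary step we solve the forced system near an arbitrary smooth trajectory by the Nash--Moser theorem. We then prove a nonlinear Runge approximation theorem, which allows us to discard the kinematic boundary condition. What remains is a Hamilton--Jacobi equation, and we control it through the shape of the surface.
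\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nonlocal equations have many more local solutions than differential equations do. This was discovered by Dipierro, Savin and Valdinoci \cite{DSV17}. Ghosh, Salo and Uhlmann \cite{GSU20} then proved by duality that the solutions of
\[
((-\Delta)^s+q)u=0\quad\text{in }\Omega
\]
with exterior values supported in a fixed open set are dense in $L^2(\Omega)$. This \emph{Runge approximation} comes from the \emph{unique continuation property (UCP)}:
\begin{center}
a function that vanishes on an open set together with its fractional Laplacian is zero.
\end{center}
For $s=1/2$, the extension of \cite{CS07} identifies the UCP with uniqueness in the Cauchy problem for harmonic functions. Runge theorems are also known for fractional heat and wave equations \cite{RS20,KLW22}, and they are closely tied to approximate controllability from the exterior \cite{War19}.

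Our starting point is the work of Zimmermann \cite{Zim24} on the nonlocal viscous wave equation
\[
(\p_t^2+(-\Delta)^s\p_t+(-\Delta)^s)u+f(u)=0 .
\]
There the nonlinear forward problem is solved by an implicit function theorem. A Runge theorem for the linear equation is proved by duality, with the UCP applied at each fixed time. The decisive point is that the approximation holds in a topology strong enough to pass to the limit in the nonlinear terms, and this is used to recover $f$ from exterior measurements. We carry this scheme over to a control problem for a quasilinear nonlocal wave equation, the water wave system.

Let $\T^d=(\R/2\pi\Z)^d$ with $d\geq1$. The fluid occupies $\Omega_{\eta(t)}=\{(x,y)\in\T^d\times\R:\,-1<y<\eta(t,x)\}$, and its velocity potential $\phi$ satisfies
\begin{equation}\label{eq:WW}
\begin{cases}
\Delta_{x,y}\phi=0&\text{in }\Omega_{\eta(t)},\\
\p_y\phi=v&\text{on }\{y=-1\},\\
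\p_t\eta=\p_y\phi-\nabla\eta\cdot\nabla\phi&\text{on }\{y=\eta\},\\
\p_t\phi+\frac12|\nabla_{x,y}\phi|^2+g\eta-\sigma\kappa(\eta)=0&\text{on }\{y=\eta\}.
\end{cases}
\end{equation}
Here $\nabla=\nabla_x$ and $\kappa(\eta)=\nabla\cdot(\nabla\eta/\sqrt{1+|\nabla\eta|^2})$. The constants $g\geq0$ and $\sigma\geq0$ are gravity and surface tension. The control $v$ is supported in a nonempty open set $\Gamma\subset\T^d$. As usual, the unknown is $U=(\eta,\psi)$ with $\psi=\phi|_{y=\eta}$.

The controllability results for water waves that we know are of two kinds.
\begin{enumerate}[(i)]
\item \emph{Linearized equations.} Control and stabilization through the normal velocity on a part of the rigid boundary were studied by Reid and Russell \cite{RR85}, Mottelet \cite{Mot00}, and Su, Tucsnak and Weiss \cite{STW20}.
\item \emph{Small data and surface pressure.} For $\sigma>0$ and $d=1$, Alazard, Baldi and Han-Kwan \cite{ABH18} proved local exact controllability near rest by a localized pressure on the free surface. Zhu \cite{Zhu20} extended this to higher dimensions under the geometric control condition.
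\end{enumerate}
For the nonlinear system there are also stabilization and boundary observability results of Alazard \cite{Ala17,Ala18}. To our knowledge, no controllability result for the nonlinear system covers a control on the rigid boundary, or large data, or the case $\sigma=0$. This leads to the following question.

\begin{question}\label{q}
Is the nonlinear system \eqref{eq:WW} approximately controllable by the flux $v$? If so, does this hold for large data?
\end{question}

The main obstruction is that $v$ reaches the surface through a smoothing operator. The controls of the linearized system therefore become unbounded as the accuracy improves, and a perturbation argument around rest does not apply, even for small data. We answer Question~\ref{q} by showing that the potential generated by these very large fluxes can be kept bounded near the free surface.

\subsection{Water waves and related models}

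The linearization of \eqref{eq:WW} at rest is the nonlocal wave equation
\[
\p_t^2\eta+|D|\tanh|D|\,(g-\sigma\Delta)\eta=(\cosh|D|)^{-1}\p_tv .
\]
Its right hand side is analytic in $x$ and is generated by data on a small remote set. It plays the role that the source $-(-\Delta)^s\varphi|_\Omega$, produced by an exterior value $\varphi$, plays for the fractional wave equation. As in the boundary control of the Euler equations \cite{Cor96,Gla00}, fluid enters and leaves through $\Gamma$. The entering fluid is irrotational. Two other ways of acting on the waves are common.
\begin{enumerate}[(M1)]
\item One adds an exterior pressure $P(t,x)$ to the left hand side of the last equation in \eqref{eq:WW}. This is the control used in \cite{ABH18,Zhu20}.
\item One moves an impermeable bottom, as in \cite{Igu11,NDZ15}. The second line of \eqref{eq:WW} is the usual approximation of this model for small displacements. We do not treat the moving bottom itself.
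\end{enumerate}

\subsection{Main results}

A \emph{state} is a pair $(\eta,\psi)\in C^\infty(\T^d)^2$ with $\eta>-1$ and $\int\eta\,dx=0$. Additive constants in $\psi$ have no physical meaning, so we set
\[
\dist_k(U,U')=\|\eta-\eta'\|_{C^k(\T^d)}+\|\nabla\psi-\nabla\psi'\|_{C^k(\T^d)} .
\]
A \emph{control} is a function $v\in C^\infty([0,T]\times\T^d)$ that is supported in $(0,T]\times\Gamma$ and satisfies $\int v(t,x)\,dx=0$ for all $t$. In all statements, $d\geq1$, $T>0$ and the nonempty open set $\Gamma$ are arbitrary.

\begin{theorem}[Global controllability with surface tension]\label{thm:global}
Let $\sigma>0$ and $g\geq0$. For any states $U_0,U_1$, any $k\in\N$ and any $\eps>0$, there is a control $v\in C_c^\infty((0,T)\times\Gamma)$ such that \eqref{eq:WW} has a unique smooth solution $U$ on $[0,T]$ with $U(0)=U_0$, and
\[
\dist_k(U(T),U_1)<\eps .
\]
\end{theorem}

Since $v$ vanishes near $t=0$ and $t=T$, the states at these times determine the velocity in the whole fluid. One can also prescribe the motion at all intermediate times.

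\begin{theorem}[Approximation of arbitrary motions]\label{thm:track}
Let $\sigma>0$ and $g\geq0$, and let $\bar U(t)$, $0\leq t\leq T$, be any smooth path of states. For any $k\in\N$ and $\eps>0$ there is a control $v$ such that \eqref{eq:WW} has a unique smooth solution $U$ on $[0,T]$ with $U(0)=\bar U(0)$, and
\[
\sup_{0\leq t\leq T}\dist_k(U(t),\bar U(t))<\eps .
\]
\end{theorem}

For $\sigma=0$ the natural class consists of the solutions satisfying the \emph{Taylor sign condition} $a>0$, with $a$ defined in \eqref{eq:BVa}.

\begin{theorem}[Local controllability of gravity waves]\label{thm:gravity}
Let $\sigma=0$ and $g>0$. There are $l\in\N$ and $\delta>0$, depending only on $d,g,T$, with the following property. For any states $U_0,U_1$ with $\dist_l(U_j,0)<\delta$, any $k\in\N$ and any $\eps>0$, there is a control $v\in C_c^\infty((0,T)\times\Gamma)$ such that \eqref{eq:WW} has a unique smooth solution $U$ on $[0,T]$ with $U(0)=U_0$. This solution satisfies $a>0$ and $\dist_k(U(T),U_1)<\eps$.
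\end{theorem}

The neighborhood does not depend on $k$, $\eps$ or $\Gamma$. Remark~\ref{rem:obstruction} shows that some size restriction is necessary. Finally, if the pressure of (M1) is available as well, the local theorem of \cite{ABH18} becomes global.

\begin{corollary}[Global exact controllability]\label{cor:exact}
Let $d=1$ and $g,\sigma>0$, and let $\omega\subset\T$ be nonempty and open. Any two states are joined exactly in time $T$, up to a constant in $\psi$, by a solution with a flux $v\in C_c^\infty((0,T)\times\Gamma)$ and a pressure $P$ supported in $[0,T]\times\omega$.
\end{corollary}

\begin{remark}
The arguments are qualitative. We obtain no bound on the size of $v$, and we do not claim exact controllability by the flux alone.
\end{remark}

\subsection{Related methods in the control of fluids}

Besides the scheme of \cite{GSU20,Zim24}, we use the following known ideas.
\begin{enumerate}[(i)]
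\item Potential flows are the basis of the return method for the Euler equations \cite{Cor96,Gla00}. Glass and Horsin \cite{GH10} combined them with Runge's theorem to move prescribed sets of fluid particles.
\item Glass, Kolumb\'an and Sueur \cite{GKS20} steered an immersed rigid body by a remote flux, using the quadratic term in Bernoulli's law. In Lemma~\ref{lem:average} we use this term too, together with averaging as for Kapitza's pendulum.
\item The Nash--Moser approach and the good unknown in Section~\ref{sec:wp} follow Lannes \cite{Lan05}; see \cite{MZ09} for $\sigma>0$. Time derivatives are used in energy estimates for capillary waves in \cite{RT11,Lan13}. We give proofs, because we need a forced version on a long time interval.
\item Lemma~\ref{lem:connect} treats an underdetermined equation in the manner of Nash and Gromov \cite{Gro86}.
\end{enumerate}

\subsection{Organization of the article}

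Section~\ref{sec:prelim} collects facts on tame maps and on the Dirichlet to Neumann operator. In Section~\ref{sec:wp} we study the linearized and the nonlinear forced system. Section~\ref{sec:runge} contains the Runge approximation, first for harmonic functions (Proposition~\ref{prop:runge}) and then for water waves (Theorem~\ref{thm:runge}). We prove Theorem~\ref{thm:gravity} in Section~\ref{sec:gravity}, and the results with surface tension in Section~\ref{sec:capillary}.

\section{Preliminaries}\label{sec:prelim}

We write $H^s=H^s(\T^d)$, $\langle\cdot,\cdot\rangle$ for the $L^2(\T^d)$ pairing, and $\Pi u$ for the mean of $u$ in $x$. The symbol $\|u\|_k$ denotes the $C^k$ norm in all variables on which $u$ depends, and $\p^\alpha$ denotes a derivative in $(t,x)$. For a function $w(t,x,y)$ we put $w|_\eta=w(t,x,\eta(t,x))$. A smooth function is \emph{flat} at $t_0$ if it vanishes to infinite order on $\{t=t_0\}$. We denote by $C^\infty_\flat$ the smooth functions on $[0,T]\times\T^n$ that are flat at $t=0$. We often use the interpolation inequality
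\begin{equation}\label{eq:interp}
\|u\|_{r+i}\|u'\|_{r'+j}\leq C\big(\|u\|_{r+i+j}\|u'\|_{r'}+\|u\|_{r}\|u'\|_{r'+i+j}\big).
\end{equation}

\subsection{Tame maps and the Nash--Moser theorem}

We use the terminology of Hamilton \cite{Ham82}. A continuous map $\Phi$ is \emph{tame} if each point has a neighborhood on which $\|\Phi(u)\|_k\leq C_k(1+\|u\|_{k+r})$ for all $k$, with $r$ fixed. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. The following facts come from \cite[Part II, \S\S1--3]{Ham82}.
\begin{enumerate}[(T1)]
\item The space $C^\infty([0,T]\times\T^n)$ is tame, and so is its subspace of functions flat at both ends. Hence $C^\infty_\flat$ and the subspaces given by $\Pi u=0$ are tame, being tame direct summands of products of these.
\item Nonlinear differential operators, the map $(w,\eta)\mapsto w|_\eta$, and compositions of smooth tame maps are smooth tame.
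\item If a smooth tame family of linear maps is invertible, and the inverses satisfy locally uniform tame estimates, then the family of inverses is smooth tame. (Its continuity follows from $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$.)
\end{enumerate}

\begin{theorem}[{\cite[Part III, Theorems 1.1.1 and 1.1.3]{Ham82}}]\label{thm:NM}
Let $\Phi$ be a smooth tame map between tame spaces, defined near $0$, with $\Phi(0)=0$. Suppose that near $0$ the derivatives $d\Phi(u)$ have a smooth tame family of right inverses. Then there is a smooth tame map $\Psi$, defined near $0$, with $\Psi(0)=0$ and $\Phi\circ\Psi=\mathrm{id}$.
\end{theorem}

We have $\Psi(f)=\int_0^1d\Psi(\tau f)f\,d\tau$, and $d\Psi$ is jointly continuous. So for every $k$ there are $l,\delta,C$ such that
\begin{equation}\label{eq:lip}
\|\Psi(f)\|_k\leq C\|f\|_l\qquad\text{whenever }\|f\|_l<\delta .
\end{equation}

\subsection{The Dirichlet to Neumann operator}

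Let $\phi$ be harmonic in $\Omega_\eta$, with $\phi|_\eta=\theta$ and $\p_y\phi=0$ on the bottom. We set
\[
G(\eta)\theta=(\p_y\phi-\nabla\eta\cdot\nabla\phi)|_\eta .
\]
This function has mean zero. If $\eta$ is smooth in $(t,x)$, then $G(\eta(t))$ is a smooth family of elliptic pseudodifferential operators of order one with positive principal symbol \cite[Chapter 7, \S11]{Tay11}. We also recall the shape derivative \cite[Theorem 3.21]{Lan13}:
\begin{equation}\label{eq:shape}
dG(\eta)[\zeta]\theta=-G(\eta)\big(\zeta\,\p_y\phi|_\eta\big)-\nabla\cdot\big(\zeta\,\nabla\phi|_\eta\big).
\end{equation}

\begin{lemma}\label{lem:DN}
Let $-\frac12\leq s\leq\frac52$. Let $\eta$ be smooth on $[0,T]\times\T^d$, with $\|\eta\|_6\leq M$ and $\eta\geq-1+1/M$. Write $G=G(\eta(t))$. The following statements hold with constants that depend on $\eta$ only through $M$.
\begin{enumerate}[(i)]
\item The operator $G_1=G+\Pi$ is symmetric, it is an isomorphism $H^{s+1}\to H^s$, and $\langle G_1\theta,\theta\rangle\simeq\|\theta\|_{H^{1/2}}^2$.
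\item One has $\p^\alpha(G\theta)=\sum_{\beta\leq\alpha}\binom{\alpha}{\beta}G^{(\beta)}\p^{\alpha-\beta}\theta$, where
\[
\|G^{(\beta)}(t)\|_{H^{s+1}\to H^s}\leq C_\beta(1+\|\eta\|_{|\beta|+5}).
\]
\item For a smooth vector field $V$ on $\T^d$, $|\langle G\theta,V\cdot\nabla\theta\rangle|\leq C\|V\|_1\|\theta\|^2_{H^{1/2}}$.
\end{enumerate}
Moreover, $(\eta,\theta)\mapsto G(\eta)\theta$ is a smooth tame map on functions of $(t,x)$.
\end{lemma}

\begin{proof}
The substitution $y=-1+(1+\eta)z$ maps $S=\T^d\times(0,1)$ onto $\Omega_\eta$. It turns the Laplace equation into $\operatorname{div}(\gamma\nabla_{x,z}\Theta)=0$, where the symmetric positive definite matrix $\gamma$ is a smooth function of $(z,\eta,\nabla\eta)$. If $\Theta$ corresponds to $\phi$, then
\begin{equation}\label{eq:form}
\langle G\theta,\Theta'|_{z=1}\rangle=\int_S\gamma\nabla_{x,z}\Theta\cdot\nabla_{x,z}\Theta'\qquad\text{for all }\Theta'\in H^1(S).
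\end{equation}
This gives symmetry and coercivity. The mixed problem and the Neumann problem in $S$ are solved, in $H^1(S)$ and in $H^4(S)$, by inverting operators that depend smoothly on $\eta\in C^5(\T^d)$. Hence $\eta\mapsto G(\eta)$ is smooth from $\{\eta\in C^5(\T^d):\eta>-1\}$ to $\mathcal L(H^{s+1},H^s)$, and $G_1$ is invertible. This holds for $s=-\frac12$ and $s=\frac52$, and by interpolation in between. The functions $\eta(t)$ under consideration lie in a compact subset of this open set that depends only on $M$. On it, $G_1^{-1}$ and every derivative $d^jG$ are bounded. This proves (i).

The map $G$ commutes with simultaneous translations of $\eta$ and $\theta$. So the Leibniz formula in (ii) holds, and $G^{(\beta)}$ is a sum of terms $d^jG(\eta)[\p^{\beta_1}\eta,\dots,\p^{\beta_j}\eta]$ with $\beta_1+\dots+\beta_j=\beta$. The bound follows from \eqref{eq:interp}. Taking $s=0$ and using Sobolev embedding and \eqref{eq:interp} again, we get continuity and tame estimates for $G(\eta)\theta$. The same argument applies to $d^jG(\eta)[\zeta_1,\dots,\zeta_j]\theta$.

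For (iii), take $\Theta'=V\cdot\nabla_x\Theta$ in \eqref{eq:form}. The integrand is
\[
\tfrac12V\cdot\nabla_x(\gamma\nabla_{x,z}\Theta\cdot\nabla_{x,z}\Theta)+O(\|V\|_1|\nabla_{x,z}\Theta|^2),
\]
and we integrate by parts in $x$.
\end{proof}

\subsection{Equations on the surface}\label{sec:surface}

Put
\[
H(\eta,p,n)=g\eta-\sigma\kappa(\eta)+\frac{|p|^2}{2}-\frac{(n+\nabla\eta\cdot p)^2}{2(1+|\nabla\eta|^2)} .
\]
By the chain rule, the last two lines of \eqref{eq:WW} are equivalent to $\p_t\eta=n$ and $\p_t\psi+H(\eta,\nabla\psi,n)=0$, where $n=(\p_y\phi-\nabla\eta\cdot\nabla\phi)|_\eta$. For any smooth function $w(t,x,y)$ defined near the graph of $\eta$, we set
\begin{align}
\cN(U,w)&=G(\eta)(\psi-w|_\eta)+(\p_yw-\nabla\eta\cdot\nabla w)|_\eta,\notag\\
\cP(U,w)&=\big(\p_t\eta-\cN(U,w),\ \p_t\psi+H(\eta,\nabla\psi,\cN(U,w))\big).\label{eq:P}
\end{align}
If $w$ is harmonic in $\Omega_{\eta(t)}$ and $\p_yw=v$ on the bottom, then $n=\cN(U,w)$. In that case \eqref{eq:WW} is equivalent to $\cP(U,w)=0$. We will also use \eqref{eq:P} for $w$ that are not harmonic.

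To $U$ and a function $n$ we associate
\begin{equation}\label{eq:BVa}
B=\frac{n+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad D_t=\p_t+V\cdot\nabla,\qquad a=g+D_tB .
\end{equation}
We take $n=\cN(U,w)$ when working with $\cP$, and $n=\p_t\eta$ otherwise. The two choices agree on solutions, and then $(V,B)$ is the fluid velocity at the surface. Let $\cK=-d\kappa(\eta)$. This is a nonnegative elliptic operator of second order in divergence form, whose coefficients are smooth functions of $\nabla\eta$. The derivative of $H(\eta,\nabla\psi,n)$ in the direction $(\zeta,\dot\psi,\dot n)$ is
\begin{equation}\label{eq:dH}
g\zeta+\sigma\cK\zeta+V\cdot\nabla\dot\psi-B\dot n-BV\cdot\nabla\zeta .
\end{equation}

Given a state at a time $t_0$, the unforced system $\cP(U,0)=0$ determines recursively a formal power series in $t-t_0$. We call it the \emph{formal solution}. Its coefficients depend continuously on the state in $C^\infty$, they vanish for the rest state, and those of $\eta$ have mean zero.

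We shall use Borel's lemma in the following form. Any two series at the ends of an interval are the Taylor series of one smooth function. This function has mean zero if the coefficients do. It can be chosen in a prescribed $C^\infty$ neighborhood of $0$ if sufficiently many of the first coefficients are sufficiently small, since the tail of Borel's series can be made arbitrarily small in any given $C^l$ norm.

\section{Well-posedness theory of the forced system}\label{sec:wp}

\subsection{The linearized system}

Let $m=(\eta,V,a,c)$ be arbitrary smooth coefficients on $[0,T]\times\T^d$ such that
\begin{equation}\label{eq:M}
\|m\|_6\leq M,\qquad\eta\geq-1+1/M,\qquad\text{and }\ a\geq1/M\ \text{ if }\sigma=0 .
\end{equation}
For $Z=(\zeta,\theta)$ let
\begin{equation}\label{eq:L}
LZ=\big(D_t\zeta+c\zeta-G(\eta)\theta,\ \ D_t\theta+a\zeta+\sigma\cK\zeta\big).
\end{equation}
We use the following spaces and operators:
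\[
\begin{array}{llll}
\sigma>0:\quad&X_0=H^1\times H^{1/2},\quad&X_1=H^{5/2}\times H^2,\quad&K=1+\sigma\cK,\\[2pt]
\sigma=0:\quad&X_0=L^2\times H^{1/2},&X_1=H^1\times H^{3/2},&K=a .
\end{array}
\]

\begin{proposition}\label{prop:linear}
Assume \eqref{eq:M}. Every smooth $Z$ satisfies
\begin{equation}\label{eq:energy}
\|Z(t)\|_{X_0}\leq C\Big(\|Z(0)\|_{X_0}+\int_0^t\|LZ\|_{X_0}\,dt'\Big).
\end{equation}
The operator $L$ is a bijection of $(C^\infty_\flat)^2$, and for $Z$ in this space
\begin{equation}\label{eq:tame}
\|Z\|_k\leq C_k\big(\|LZ\|_{k+d+1}+\|m\|_{k+d+6}\|LZ\|_1\big),\qquad k\in\N .
\end{equation}
The constants depend on $m$ only through $M$.
\end{proposition}

\begin{proof}
Write $L=\p_t+\cA$, with $\cA=V\cdot\nabla+\cA_0+R$ and
\[
\cA_0=\begin{pmatrix}0&-G_1\\K&0\end{pmatrix},\qquad R=\begin{pmatrix}c&\Pi\\ a'&0\end{pmatrix}.
\]
Here $a'=a-1$ if $\sigma>0$, and $a'=0$ if $\sigma=0$. In both cases $R$ is bounded on $X_0$.

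\smallskip\noindent\emph{Step 1: Energy estimate.}
The energy $E=\langle K\zeta,\zeta\rangle+\langle G_1\theta,\theta\rangle$ is equivalent to $\|Z\|_{X_0}^2$. When we differentiate it in time, the two terms coming from $\cA_0$ cancel. The terms containing $\p_tK$, $\p_tG$ or $R$ are $O(E)$, by Lemma~\ref{lem:DN}(ii). The term $\langle K\zeta,V\cdot\nabla\zeta\rangle$ is $O(E)$ by integration by parts, and $\langle G_1\theta,V\cdot\nabla\theta\rangle$ is $O(E)$ by Lemma~\ref{lem:DN}(iii). Thus
\[
|E'|\leq CE+CE^{1/2}\|LZ\|_{X_0}.
\]
This gives \eqref{eq:energy}, and also its analogue backward in time.

\smallskip\noindent\emph{Step 2: Existence.}
In this step the constants may depend on all derivatives of $m$. Step 1 remains valid if $R$ is replaced by any smooth family of pseudodifferential matrices of the following type: the diagonal entries have order $0$, the upper right entry is smoothing, and the lower left entry has order $0$ and vanishes if $\sigma=0$.

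The operator $Q=-\cA_0^2=\diag(G_1K,KG_1)$ is invertible and commutes with $\cA_0$. Its entries are scalar and elliptic, of order $3$ if $\sigma>0$ and of order $1$ if $\sigma=0$. For $j\in\Z$, the difference $Q^jD_tQ^{-j}-D_t$ is diagonal of order $0$. Hence $Q^jLQ^{-j}=D_t+\cA_0+R_j$, with $R_j$ of the type just described. So the forward and backward energy estimates hold in each space $Q^{-j}X_0$. These are products of Sobolev spaces of arbitrarily high and low orders. If $L^*$ is the formal $L^2$ adjoint and $J(\zeta,\theta)=(\theta,-\zeta)$, then $-J^{-1}L^*J$ again has this form.

Consequently, for each $s$ there is $s'$ such that
\[
\sup_t\|Y(t)\|_{H^{-s'}}\leq C\|L^*Y\|_{L^2(0,T;H^{-s})}
\]
for all smooth $Y$ with $Y(T)=0$. Let $f$ be smooth. The Hahn--Banach theorem, applied to the functional $L^*Y\mapsto\int_0^T\langle f,Y\rangle\,dt$, gives $Z\in L^2(0,T;H^s)$ with $LZ=f$ and $Z(0)=0$. For large $s$ this solution is unique by \eqref{eq:energy}, so it does not depend on $s$. The equation then shows that $Z$ is smooth. It also shows that $Z$ is flat at $t=0$ if $f$ is.

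\smallskip\noindent\emph{Step 3: Tame estimate.}
We first claim that at each time
\begin{equation}\label{eq:ell}
\|Z\|_{X_1}\leq C\Big(\sum_{|\alpha|\leq1}\|\p^\alpha Z\|_{X_0}+\|LZ\|_{X_0}\Big).
\end{equation}
For $\sigma=0$ this is clear. For $\sigma>0$ it holds because $\cA_0\colon X_1\to X_0$ is an isomorphism and $\cA_0Z=LZ-D_tZ-RZ$.

Let $f=LZ$ and $b_j=1+\|m\|_{j+6}$. Then $b_0\leq C$, and $b_ib_j\leq Cb_{i+j}$ by \eqref{eq:interp}. Lemma~\ref{lem:DN}(ii) and the chain rule give
\[
L\p^\alpha Z=\p^\alpha f-\sum_{0\neq\beta\leq\alpha}\binom{\alpha}{\beta}\cA^{(\beta)}\p^{\alpha-\beta}Z,
\qquad\|\cA^{(\beta)}\|_{X_1\to X_0}\leq Cb_{|\beta|-1}.
\]
Let $e_k(t)$ and $n_k(t)$ be the sums over $|\alpha|\leq k$ of the norms of $\p^\alpha Z(t)$ in $X_0$ and in $X_1$, respectively, and let $n_{-1}=0$. Put $F_k=\sum_{j=0}^kb_j\|f\|_{k-j+1}$, so that $b_jF_k\leq CF_{k+j}$. Then
\begin{equation}\label{eq:comm}
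\sum_{|\alpha|\leq k}\|L\p^\alpha Z\|_{X_0}\leq C\Big(F_k+\sum_{j=1}^kb_{j-1}n_{k-j}\Big).
\end{equation}
We prove by induction that $e_k+n_{k-1}\leq C_kF_k$ on $[0,T]$. The case $k=0$ is \eqref{eq:energy}. Let $k\geq1$, and assume that $n_i\leq CF_{i+1}$ for $i\leq k-2$. We apply \eqref{eq:ell} to $\p^\alpha Z$ with $|\alpha|\leq k-1$, and use \eqref{eq:comm} with $k-1$ in place of $k$. This yields
\[
n_{k-1}\leq C(e_k+F_k).
\]
In \eqref{eq:comm}, the terms with $j\geq2$ are at most $Cb_{j-1}F_{k-j+1}\leq CF_k$. Hence the right hand side of \eqref{eq:comm} is at most $C(e_k+F_k)$. Since $e_k(0)=0$, the estimate \eqref{eq:energy} and Gronwall's lemma give $e_k\leq CF_k$. This closes the induction.

Finally, $\|Z\|_k\leq C\sup_te_{k+d}$ by Sobolev embedding. Estimating $F_{k+d}$ by \eqref{eq:interp} proves \eqref{eq:tame}.
\end{proof}

\subsection{The solution map of the nonlinear system}

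\begin{lemma}\label{lem:lin}
Let $(f_1,f_2)=d_U\cP(U,w)(\zeta,\dot\psi)$ and $\theta=\dot\psi-B\zeta$. Then
\[
L(\zeta,\theta)=(f_1,\,f_2-Bf_1),
\]
where $V$ and $a$ are given by \eqref{eq:BVa}, and $c=\nabla\cdot V-(\Delta_{x,y}w)|_\eta$.
\end{lemma}

\begin{proof}
Let $\phi'$ be the harmonic extension of $\psi-w|_\eta$ with zero Neumann data on the bottom. Then $(V,B)=\nabla_{x,y}(\phi'+w)|_\eta$. The variation of $w|_\eta$ is $\zeta\,\p_yw|_\eta$. The variation of $(\p_yw-\nabla\eta\cdot\nabla w)|_\eta$ is
\[
-\nabla\cdot(\zeta\,\nabla w|_\eta)+\zeta\,(\Delta_{x,y}w)|_\eta .
\]
Together with \eqref{eq:shape}, this shows that the variation of $\cN$ is $\dot n=G\theta-V\cdot\nabla\zeta-c\zeta$. Since $f_1=\p_t\zeta-\dot n$, we get the first component. Inserting $\dot n=\p_t\zeta-f_1$ in \eqref{eq:dH} gives
\[
f_2-Bf_1=D_t\dot\psi-BD_t\zeta+g\zeta+\sigma\cK\zeta=D_t\theta+a\zeta+\sigma\cK\zeta.\qedhere
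\]
\end{proof}

Only the values of $w$ near the surface enter $\cP$. We may therefore take $w$ to be $2\pi$-periodic in $y$.

\begin{theorem}[Solution map]\label{thm:solmap}
Let $U^*$ and $w^*\in C^\infty([0,T]\times\T^{d+1})$ be smooth and satisfy $\cP(U^*,w^*)=0$. Assume that $\eta^*>-1$, and that $a>0$ if $\sigma=0$. For every $k$ there are $l,\delta,C$ with the following property. If $w-w^*\in C^\infty_\flat$ and $\|w-w^*\|_l<\delta$, then there is a smooth $U$ on $[0,T]\times\T^d$ with
\[
\cP(U,w)=0,\qquad U(0)=U^*(0),\qquad\|U-U^*\|_k\leq C\|w-w^*\|_l .
\]
\end{theorem}

\begin{proof}
For small $p$ and $W$, both flat at $t=0$, let
\[
\Phi(p,W)=\big(p,\ \cP(U^*+W,w^*+p)\big).
\]
The Taylor series of $\cP(U,w)$ at $t=0$ depends only on those of $U$ and $w$. So $\Phi$ takes values in flat functions, and $\Phi(0)=0$. By (T2) and Lemma~\ref{lem:DN}, the map $\Phi$ is smooth tame, and so are $B$ and $m$ as functions of $(p,W)$. Condition \eqref{eq:M} holds near $0$ with a fixed $M$. By Lemma~\ref{lem:lin}, Proposition~\ref{prop:linear} and (T3), the operator $d_U\cP$ has a smooth tame family of inverses. The derivative $d\Phi$ is triangular, so it has one too. We apply Theorem~\ref{thm:NM} and \eqref{eq:lip} at the point $(w-w^*,0)$.
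\end{proof}

\begin{lemma}[Uniqueness]\label{lem:unique}
Two smooth solutions $U,U'$ of \eqref{eq:WW} with the same $v$ and the same initial state coincide, provided that $\sigma>0$ or that $U$ satisfies $a>0$.
\end{lemma}

\begin{proof}
Choose $w$ harmonic in a slab containing both fluid domains, with $\p_yw=v$ on the bottom. Let $W=U'-U$. By Taylor's formula, at each time and for some $l$,
\[
\|d_U\cP(U,w)W\|_{H^1}\leq C\|W\|_{H^l}^2\leq C\|W\|_{L^2}\|W\|_{H^{2l}}\leq C'\|W\|_{L^2}.
\]
Now Lemma~\ref{lem:lin}, \eqref{eq:energy} and Gronwall's lemma give $W=0$.
\end{proof}

\section{Runge approximation}\label{sec:runge}

\subsection{Runge approximation for the potential}

Fix $Y>0$ and let $S=\T^d\times(-1,Y)$. The \emph{Runge set} is
\[
\cR_\Gamma=\big\{w\in C^\infty(\overline S):\ \Delta_{x,y}w=0,\ \ \p_yw|_{y=-1}\in C_c^\infty(\Gamma),\ \ \Pi(\p_yw|_{y=-1})=0\big\}.
\]
A \emph{band} is a set $D=\{\beta_-(x)<y<\beta_+(x)\}$, where $\beta_-<\beta_+$ are smooth. The \emph{flux} of a harmonic function $h$ in $D$ is $\int(\p_yh-\nabla\beta\cdot\nabla h)|_\beta\,dx$. It does not depend on the choice of the graph $y=\beta(x)$ in $D$.

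\begin{proposition}\label{prop:runge}
Let $D\subset S$ be a band. Every harmonic function in $D$ with zero flux is a limit in $C^\infty(D)$ of elements of $\cR_\Gamma$.
\end{proposition}

\begin{proof}
Let $\mu$ be a distribution with compact support in $D$ that annihilates $\cR_\Gamma$. By the Hahn--Banach theorem, it suffices to show that $\mu(h)=0$ for every $h$ as in the statement.

Constants belong to $\cR_\Gamma$, so $\mu(1)=0$. Hence there is a solution $u$ of the dual problem
\[
-\Delta_{x,y}u=\mu\ \text{ in }S,\qquad\p_yu=0\ \text{ on }\p S ,
\]
and it is smooth away from the support of $\mu$. Let $v\in C_c^\infty(\Gamma)$ and $v'\in C^\infty(\T^d)$ have mean zero. Let $w\in\cR_\Gamma$ satisfy $\p_yw=v$ on the bottom and $\p_yw=v'$ on the top. Green's formula gives
\[
0=\mu(w)=\langle u(\cdot,Y),v'\rangle-\langle u(\cdot,-1),v\rangle .
\]
Thus $u$ equals a constant $c_-$ on $\Gamma\times\{-1\}$ and a constant $c_+$ on the top.

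Choose $\tau>0$ so small that $\mu$ is supported in $\{\beta_-+2\tau<y<\beta_+-2\tau\}$. The function $u-c_-$ has zero Cauchy data on $\Gamma\times\{-1\}$. By unique continuation it vanishes in the connected set $\{-1<y<\beta_-+2\tau\}$. In the same way, $u=c_+$ in $\{\beta_+-2\tau<y<Y\}$. Green's formula in $\{\beta_-+\tau<y<\beta_+-\tau\}$ now shows that $\mu(h)$ equals $c_+-c_-$ times the flux of $h$. So $\mu(h)=0$.
\end{proof}

Next we let the band move. For a fixed smooth function $\eta^*(t,x)$, put
\[
\Sigma_\rho=\{(t,x,y):\ 0\leq t\leq T,\ |y-\eta^*(t,x)|<\rho\}.
\]

\begin{corollary}\label{cor:runge}
Suppose that $\Sigma_\rho\subset[0,T]\times S$. Let $h\in C^\infty(\Sigma_\rho)$ be flat at $t=0$, and harmonic with zero flux for each $t$. For every $l$, the function $h$ is a limit in $C^l(\overline{\Sigma_{\rho/2}})$ of finite sums
\[
w=\sum_i\lambda_i(t)w_i(x,y),\qquad w_i\in\cR_\Gamma,\quad\lambda_i\in C^\infty([0,T]),
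\]
in which each $\lambda_i$ vanishes near $t=0$. If $h$ is also flat at $t=T$, the $\lambda_i$ can be taken to vanish near $T$ as well.
\end{corollary}

\begin{proof}
By flatness, we can cut $h$ off near the relevant endpoints with an arbitrarily small error in $C^l(\overline{\Sigma_{\rho/2}})$. By a partition of unity in $t$, it then suffices to approximate $h$ on a closed time interval $I\ni t_0$ on which $|\eta^*(t)-\eta^*(t_0)|<\rho/8$.

For $t\in I$, the function $h(t)$ is harmonic in the fixed band $D=\{|y-\eta^*(t_0)|<3\rho/4\}$. The sections of $\overline{\Sigma_{\rho/2}}$ for these $t$ lie in one compact subset of $D$. The Bernstein polynomials of $t\mapsto h(t)$ converge to $h$ in $C^l(I;C^\infty(D))$, and their coefficients are harmonic in $D$ with zero flux. We approximate these coefficients by Proposition~\ref{prop:runge}.
\end{proof}

\subsection{Runge approximation for water waves}

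We now drop the kinematic equation and keep only Bernoulli's law. Let
\[
\cB(U)=\p_t\psi+H(\eta,\nabla\psi,\p_t\eta).
\]
This is a differential operator. The \emph{defect} of $U$ is $F=\p_t\eta-G(\eta)\psi$.

\begin{definition}
A \emph{virtual solution} is a smooth path of states $U$ on $[0,T]$ such that $\cB(U)=0$, the defect is flat at $t=0$, and $a>0$ if $\sigma=0$.
\end{definition}

\begin{theorem}[Nonlinear Runge approximation]\label{thm:runge}
Let $U^*$ be a virtual solution, $k\in\N$ and $\eps>0$. There is a control $v$ such that \eqref{eq:WW} has a smooth solution $U$ on $[0,T]$ with
\[
U(0)=U^*(0),\qquad\|U-U^*\|_k<\eps .
\]
If the defect of $U^*$ is also flat at $t=T$, one can take $v\in C_c^\infty((0,T)\times\Gamma)$.
\end{theorem}

\begin{proof}
We may assume $k\geq2$. Let $F$ be the defect of $U^*$, and note that $\Pi F=0$. Take $Y=3+\max\eta^*$.

\smallskip\noindent\emph{Step 1: A potential that produces the defect.}
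For a function $f$ on $\T^d$, let $f^+$ be its harmonic extension to the region $\{\eta^*<y<Y\}$ \emph{above} the surface, with $\p_yf^+=0$ at $y=Y$. Put
\[
G^+f=-(\p_yf^+-\nabla\eta^*\cdot\nabla f^+)|_{\eta^*}.
\]
After a reflection, this is a Dirichlet to Neumann operator of the same kind as $G=G(\eta^*)$. Hence $G+G^++\Pi$ is a smooth family of positive elliptic operators, and it is invertible. Let
\[
f=-(G+G^++\Pi)^{-1}F .
\]
Taking means gives $\Pi f=0$. The function $f^+$ is smooth in $(t,x,y)$ up to the surface, it has zero flux, and it is flat at every time at which $F$ is flat.

We extend $f^+$ below the surface by a linear extension operator in the variable $y-\eta^*$. We then multiply by a cutoff that equals $1$ on $\Sigma_1$ and is supported in $\Sigma_2$, and periodize in $y$. Call the result $w^*$. It has the same flatness as $F$, and
\[
\cN(U^*,w^*)=G\psi^*-Gf-G^+f=G\psi^*+F=\p_t\eta^* .
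\]
Since $\cB(U^*)=0$, we obtain $\cP(U^*,w^*)=0$. Let $l,\delta,C$ be given by Theorem~\ref{thm:solmap}.

\smallskip\noindent\emph{Step 2: Harmonicity on both sides of the surface.}
For small $\rho>0$ let
\[
h(t,x,y)=2w^*(t,x,y+\rho)-w^*(t,x,y+2\rho).
\]
The function $w^*$ is harmonic with zero flux for $0<y-\eta^*<1$. So $h$ is harmonic with zero flux in $\Sigma_\rho$. The terms of first order in $\rho$ cancel, and therefore
\[
\|h-w^*\|_l\leq C_1\rho^2
\]
with $C_1$ independent of $\rho$.

\smallskip\noindent\emph{Step 3: Approximation.}
Fix $\chi\in C_c^\infty((-\frac12,\frac12))$ with $\chi=1$ on $[-\frac14,\frac14]$. By Corollary~\ref{cor:runge}, there is $w=\sum\lambda_iw_i$ so close to $h$ on $\overline{\Sigma_{\rho/2}}$ that
\[
p=\chi\big((y-\eta^*)/\rho\big)\,(w-h)
\]
satisfies $\|p\|_l\leq\rho^2$. We periodize $p$ in $y$ and set $\widetilde w=h+p$. Then
\[
\widetilde w-w^*\in C^\infty_\flat,\qquad\|\widetilde w-w^*\|_l\leq(C_1+1)\rho^2,\qquad\widetilde w=w\ \text{ in }\Sigma_{\rho/4}.
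\]
For small $\rho$, Theorem~\ref{thm:solmap} gives $U$ with $\cP(U,\widetilde w)=0$, $U(0)=U^*(0)$ and
\[
\|U-U^*\|_k\leq C(C_1+1)\rho^2<\min(\eps,\rho/4).
\]
In particular, the graph of $\eta$ stays in $\Sigma_{\rho/4}$, where $\widetilde w=w$. Hence $\cP(U,w)=0$. Since $w$ is harmonic in all of $S$, the pair $U$ solves \eqref{eq:WW} with $v=\p_yw|_{y=-1}$. This $v$ has mean zero and the required support.
\end{proof}

Closeness in $C^2$ preserves the condition $a>0$. So for $k\geq2$ and small $\eps$, Lemma~\ref{lem:unique} shows that $U$ is the only smooth solution with this control. It remains to construct virtual solutions.

\section{Control problem for gravity waves}\label{sec:gravity}

\subsection{Solving Bernoulli's equation near rest}

The next lemma is also needed when $\sigma>0$.

\begin{lemma}\label{lem:connect}
Let $g+\sigma>0$ and $I=[t_0,t_1]$. There is a neighborhood $\mathcal U$ of $0$ in $C^\infty(I\times\T^d)^2$ with the following property. Let $U^0\in\mathcal U$ satisfy $\Pi\eta^0=0$, and let $\cB(U^0)$ be flat at $t_0$ and $t_1$. Then there is a smooth path of states $U$ on $I$ with $\cB(U)=0$, and with $a>0$ if $\sigma=0$. It has the same Taylor series as $U^0$ at $t_0$ and at $t_1$, up to an additive constant in $\psi$ at $t_1$.
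\end{lemma}

\begin{proof}
Let $W=(\zeta,\dot\psi)$ range over the pairs that are flat at both ends and satisfy $\Pi\zeta=0$. For small $W$ and arbitrary small $U^0$, define
\[
\Phi(U^0,W)=\Big(U^0,\ (1-\Pi)\big(\cB(U^0+W)-\cB(U^0)\big)\Big).
\]
This is a smooth tame map with $\Phi(0)=0$. Its second component is flat at both ends and has mean zero. By \eqref{eq:dH} with $\dot n=\p_t\zeta$,
\[
d\cB(\zeta,\dot\psi)=D_t(\dot\psi-B\zeta)+(a+\sigma\cK)\zeta .
\]

Near rest, $a$ is close to $g$ and the coefficients of $\cK$ are close to those of $-\Delta$. So $\mathcal E=(1-\Pi)(a+\sigma\cK)$ is coercive on functions of mean zero; for $\sigma>0$ this uses Poincar\'e's inequality. On such functions, at each time, $\mathcal E$ is an isomorphism $H^2\to L^2$ if $\sigma>0$, and $L^2\to L^2$ if $\sigma=0$. Differentiate the equation $\mathcal E\zeta=f$ by $\p^\alpha$. The commutator contains only $\p^{\alpha-\beta}\zeta$ with $\beta\neq0$, acted on by derivatives of order $|\beta|$ of the coefficients. Induction on $|\alpha|$ and \eqref{eq:interp} then show that $\mathcal E^{-1}$ satisfies tame estimates and preserves flatness. By (T3), the formulas
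\[
\zeta=\mathcal E^{-1}f,\qquad\dot\psi=B\zeta
\]
define a smooth tame right inverse of the $W$-derivative of the second component of $\Phi$. Since $d\Phi$ is triangular, Theorem~\ref{thm:NM} applies.

For $U^0$ as in the statement, we solve $\Phi(U^0,W)=(U^0,-(1-\Pi)\cB(U^0))$ with $W$ small. Then $\cB(U^0+W)=\lambda(t)$ depends only on $t$, and it is flat at both ends. Subtracting $\int_{t_0}^t\lambda$ from the second component of $U^0+W$ gives $U$. The conditions on $\eta$ and $a$ hold if $\mathcal U$ is small enough.
\end{proof}

\subsection{Controllability near rest}

\begin{proof}[Proof of Theorem~\ref{thm:gravity}]
Adding constants, we may assume that $\psi_0$ and $\psi_1$ have mean zero. Consider the formal solutions with data $U_0$ at $t=0$ and $U_1$ at $t=T$. If $l$ is large and $\delta$ is small, Borel's lemma gives $U^0\in\mathcal U$ with these Taylor series and with $\Pi\eta^0=0$. Both $\cB(U^0)$ and the defect of $U^0$ are flat at $0$ and at $T$.

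Lemma~\ref{lem:connect} now gives a virtual solution that joins $U_0$ to $U_1$, up to a constant in $\psi$. Its defect is flat at both ends, because $G(\eta)$ annihilates constants. Theorem~\ref{thm:runge} and Lemma~\ref{lem:unique} complete the proof.
\end{proof}

\begin{remark}\label{rem:obstruction}
Every smooth solution satisfies $D_t\eta=B$, and hence $D_t^2\eta=a-g$. Suppose that $\sigma=0$, $a>0$ and $\psi(0)=0$. Then $B(0)=0$, because $v(0)=0$. Following the flow of $V$ from the highest crest, we get
\[
\max\eta(T)\geq\max\eta(0)-gT^2/2 .
\]
So for a fixed $T$, Theorem~\ref{thm:gravity} cannot hold for all states.
\end{remark}

\section{Control problem with surface tension}\label{sec:capillary}

Throughout this section $\sigma>0$, so there is no condition on $a$.

\subsection{Virtual solutions by averaging}

For given $\eta$, the equation $\cB(U)=0$ is a Hamilton--Jacobi equation for $\psi$. It contains $\p_t\eta$ quadratically. A small and rapid vibration of the surface therefore adds a potential to it, and we can choose this potential.

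\begin{lemma}\label{lem:average}
Let $\bar U$ be a smooth path of states on $[0,T]$, and let $k\in\N$ and $\eps>0$. There is a virtual solution $U$ with $U(0)=\bar U(0)$, with $\eta=\bar\eta$ near $t=T$, and with
\[
\sup_{0\leq t\leq T}\dist_k(U(t),\bar U(t))<\eps .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The vibration.}
For a large constant $c_0$, the formula
\[
A^2=4(1+|\nabla\bar\eta|^2)\big(\cB(\bar U)+c_0\big)
\]
defines a smooth function $A>0$. Then $\bar\psi+c_0t$ solves the equation $\p_t\psi+\bar H(t,x,\nabla\psi)=0$, where
\[
\bar H(t,x,p)=H(\bar\eta,p,\p_t\bar\eta)-\frac{A^2}{4(1+|\nabla\bar\eta|^2)} .
\]
Let $\bar A(t,x_1)$ be the integral of $A$ over $x_2,\dots,x_d$, with $\bar A=A$ if $d=1$. Put
\[
\vartheta(t,x_1)=2\pi\int_0^{x_1}\bar A(t,s)\,ds\Big/\int_0^{2\pi}\bar A(t,s)\,ds .
\]
Then $e^{i\vartheta}$ is smooth on $[0,T]\times\T^d$. Since $\bar A$ is proportional to $\p_{x_1}\vartheta$, we have $\Pi(Ae^{i\vartheta})=0$.

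Let $(\eta^f,\psi^f)$ be smooth, with $\Pi\eta^f=0$, and let its Taylor series at $t=0$ be the formal solution with datum $\bar U(0)$. Fix $\chi\in C^\infty(\R)$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\delta>0$ define
\[
\eta_\delta=\bar\eta+\delta\,\chi\Big(\frac t\delta\Big)\chi\Big(\frac{T-t}\delta\Big)A\sin\Big(\frac t\delta+\vartheta\Big)+\Big(1-\chi\Big(\frac t\delta\Big)\Big)(\eta^f-\bar\eta).
\]
Then $\Pi\eta_\delta=0$. Moreover $\eta_\delta=\eta^f$ near $t=0$, and $\eta_\delta=\bar\eta$ near $t=T$.

In the rest of the proof, $O(\cdot)$ is uniform in $t$ and holds for any number of derivatives in $(x,p)$, locally uniformly in $p$. Since $\eta^f-\bar\eta=O(t)$, we have
\[
\eta_\delta-\bar\eta=O(\delta),\qquad\p_t\eta_\delta=O(1).
\]
In particular $\eta_\delta>-1$ for small $\delta$. On $[2\delta,T-2\delta]$ we also have $\p_t\eta_\delta=\p_t\bar\eta+A\cos(t/\delta+\vartheta)+O(\delta)$.

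Let $H_\delta(t,x,p)=H(\eta_\delta,p,\p_t\eta_\delta)$. Then $H_\delta=O(1)$, and on $[2\delta,T-2\delta]$
\[
H_\delta-\bar H=-\frac{4A(\p_t\bar\eta+\nabla\bar\eta\cdot p)\cos(t/\delta+\vartheta)+A^2\cos(2t/\delta+2\vartheta)}{4(1+|\nabla\bar\eta|^2)}+O(\delta).
\]
An integration by parts in time gives
\begin{equation}\label{eq:avg}
\int_0^t(H_\delta-\bar H)\,dt'=O(\delta),\qquad0\leq t\leq T .
\end{equation}

\smallskip\noindent\emph{Step 2: Characteristics.}
Let $\xi_\delta$ and $\bar\xi$ be the Hamiltonian vector fields of $H_\delta$ and $\bar H$ in the variables $z=(x,p)$. Let $z_\delta=(X_\delta,P_\delta)$ and $\bar z=(\bar X,\bar P)$ be their trajectories starting from $(x,\nabla\bar\psi(0,x))$. Since $\bar\psi+c_0t$ is a smooth solution, $\bar z$ exists on $[0,T]$ and $\bar P=\nabla\bar\psi(t,\bar X)$. The map $\bar X$ is then the flow of a smooth vector field on $\T^d$, so each $\bar X(t,\cdot)$ is a diffeomorphism.

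By \eqref{eq:avg}, the function $Z_\delta(t,z)=\int_0^t(\xi_\delta-\bar\xi)(t',z)\,dt'$ is $O(\delta)$. We have
\begin{align*}
z_\delta(t)-\bar z(t)={}&\int_0^t\big(\xi_\delta(t',z_\delta)-\xi_\delta(t',\bar z)\big)\,dt'\\
&+Z_\delta(t,\bar z(t))-\int_0^td_zZ_\delta(t',\bar z)\,\p_t\bar z\,dt' .
\end{align*}
The fields $\xi_\delta$ are locally Lipschitz in $z$, uniformly in $\delta$. By Gronwall's lemma, $z_\delta$ exists on $[0,T]$ for small $\delta$, and $|z_\delta-\bar z|\leq C\delta$. Gronwall's lemma also bounds every $x$-derivative of $z_\delta$ uniformly in $\delta$. By interpolation, $z_\delta(t,\cdot)\to\bar z(t,\cdot)$ in $C^\infty$, uniformly in $t$.

Thus $X_\delta(t,\cdot)$ is a diffeomorphism for all $t\in[0,T]$ when $\delta$ is small. The method of characteristics gives a smooth solution $\psi_\delta$ on $[0,T]\times\T^d$ of
\[
\p_t\psi_\delta+H_\delta(t,x,\nabla\psi_\delta)=0,\qquad\psi_\delta(0)=\bar\psi(0).
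\]
It satisfies $\nabla\psi_\delta=P_\delta\circ X_\delta^{-1}\to\nabla\bar\psi$ in $C^k(\T^d)$, uniformly in $t$.

\smallskip\noindent\emph{Step 3: The defect.}
Near $t=0$ we have $\eta_\delta=\eta^f$, and $\psi^f$ solves the equation of $\psi_\delta$ up to a flat error, with the same initial value. So $\psi_\delta$ and $\psi^f$ have the same Taylor series at $t=0$. Hence the defect of $(\eta_\delta,\psi_\delta)$ is flat at $t=0$, and this pair is the required virtual solution for small $\delta$.
\end{proof}

\subsection{Global controllability}

\begin{proof}[Proof of Theorem~\ref{thm:track}]
Combine Lemma~\ref{lem:average}, Theorem~\ref{thm:runge} and Lemma~\ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $\lambda(t)\in[0,1]$ be smooth, equal to $1$ near $t=0$ and to $0$ near $t=T/3$. Apply Lemma~\ref{lem:average} on $[0,T/3]$ to the path $\lambda(t)U_0$. We get a virtual solution starting from $U_0$ such that $\eta=0$ near $t=T/3$, and such that $\nabla\psi(T/3)$ is as small as we like in any given $C^l$ norm. Near $t=T/3$ the equation reduces to $\p_t\psi+\frac12|\nabla\psi|^2=0$. So, after subtracting a constant from $\psi$, any finite number of Taylor coefficients at $T/3$ can be made arbitrarily small.

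The reversal $(\eta,\psi)(t)\mapsto(\eta,-\psi)(T-t)$ preserves the equation $\cB=0$ and changes the sign of the defect. We apply the same construction to $(\eta_1,-\psi_1)$ and reverse it. This gives a solution of $\cB=0$ on $[2T/3,T]$ that ends at $U_1$ and whose defect is flat at $T$. Its Taylor coefficients at $2T/3$ are small in the same sense.

By Borel's lemma, these two small Taylor series are attained by some $U^0\in\mathcal U$ on $[T/3,2T/3]$ with $\Pi\eta^0=0$. Then $\cB(U^0)$ is flat at both ends, and Lemma~\ref{lem:connect} gives a solution of $\cB=0$ on the middle interval. After constants are added to $\psi$ on the second and third intervals, the three pieces fit together smoothly. They form a virtual solution from $U_0$ to $U_1$, up to a constant in $\psi$, whose defect is flat at $0$ and at $T$. Theorem~\ref{thm:runge} and Lemma~\ref{lem:unique} finish the proof.
\end{proof}

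\begin{proof}[Proof of Corollary~\ref{cor:exact}]
We use \cite[Theorem 1.1]{ABH18}, which concerns the case $d=1$, $g,\sigma>0$, $v=0$. It states that for every $\tau>0$ there are $s$ and $\delta>0$ with the following property. Any two pairs $(\eta,\psi)$ with $\Pi\eta=0$ and norm less than $\delta$ in $H^{s+1/2}\times H^s$ are joined in time $\tau$ by a solution in $C([0,\tau];H^{s+1/2}\times H^s)$, with a pressure $P\in C([0,\tau];H^s)$ supported in $[0,\tau]\times\omega$.

Take $\tau=T/3$. On $[0,T/3]$, Theorem~\ref{thm:global} steers $U_0$ into this neighborhood, up to a constant in $\psi$. It does the same for $(\eta_1,-\psi_1)$. The system \eqref{eq:WW} is invariant under $(\eta,\psi,v)(t)\mapsto(\eta,-\psi,-v)(T-t)$. So we obtain a solution on $[2T/3,T]$ that starts in this neighborhood, up to a constant in $\psi$, and ends exactly at $U_1$. We join the two pieces on the middle interval by the quoted theorem, adjusting the constants in $\psi$.
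\end{proof}

\end{document}
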